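\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\P}{\mathscr{P}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\DD}{\mathsf{D}}
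\newcommand{\pr}{\mathrm{pr}}

\title[Uniqueness by common noise for mean field games]{Uniqueness by common noise for mean field games on the Wasserstein space over a closed Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Stochastic Differential Equations (SDEs) on the Wasserstein space $\P(M)$ over a closed Riemannian manifold whose drift is the optimal feedback of a mean field game. We prove that a common noise carried by finitely many smooth vector fields, of arbitrarily small intensity, restores the uniqueness of the equilibrium. This holds for second order games with nonlocal costs and possibly non-separable Hamiltonians, in every dimension and over every finite horizon, without any monotonicity or curvature condition. The equilibrium is adapted to the common noise and is described by a Lipschitz master field. This field is the limit of the best-response iteration and, at an algebraic rate, of the solutions of the Nash systems with $n$ players. With infinitely many vector fields, existence and uniqueness in law hold for costs that are merely measurable in the measure. The proof rests on a coercivity estimate which places the optimal feedback in the Cameron--Martin space of the noise.
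\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conditional law of a particle subject to a common noise solves an SDE on the Wasserstein space $\P=\P(M)$. Such equations were studied by Wang \cite{Wang} on $\mathbb{R}^d$. On a closed manifold, Martin \cite{Martin} introduced the curvature condition $\mathrm{IWC}(K)$ and deduced from it, by synchronous coupling, stability estimates, gradient estimates and, for $K>0$, ergodicity. In these works the drift is given and regular. In mean field games, which are one of the main motivations of the theory, the drift is an unknown: it is the optimal feedback of a player who anticipates the future of the solution \cite{LL,HMC}.

Equilibria with common noise exist, in a weak sense, under general assumptions \cite{CDL}. Their uniqueness and stability are known for short horizons or under monotonicity conditions \cite{CDLL,CD,GMMZ}, and uniqueness fails in general, see \cite{BF} and Subsection \ref{S Kuramoto}. The same difficulty affects the limit of games with $n$ players. Their Nash equilibria converge in the monotone case \cite{CDLL}, whereas in general one only knows that the limit points are weak equilibria \cite{LLF}.

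In finite dimension, a non-degenerate noise makes forward-backward SDEs well-posed over any horizon \cite{Del02}. It is a well-known question whether a common noise can do the same for mean field games. The answer is positive for linear-quadratic games \cite{FT} and for finite state spaces with a Wright--Fisher noise \cite{BCCD}, two cases which are finite-dimensional. Delarue \cite{Del19} obtained uniqueness in $\mathbb{R}^d$ for a modified game, in which the players are labelled by a circle, interact with neighbouring labels and are forced by a space-time white noise. Delarue and Ouknine \cite{DO} gave an intrinsic version in dimension one, based on the rearranged stochastic heat equation \cite{DH}. These two works use the smoothing effect of an infinite-dimensional diffusion. We know of no comparable estimate for the diffusions on $\P$ constructed in higher dimension \cite{DS,Sturm}. To our knowledge, the question has remained open for the standard model, in which the common noise simply moves the players.

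This paper gives a positive answer for the standard model, in every dimension, and shows that finitely many Brownian motions suffice. We replace the synchronous coupling with a coupling in which the noise is shifted. Absorbing a smooth drift into a spatially correlated common noise by Girsanov's theorem is an idea used by Marx \cite{Marx} for McKean--Vlasov equations on the line. Shifting only the low modes is classical in the ergodic theory of SPDEs \cite{EMS,HM}. In a game, the obstacle is that the drift is itself produced by the noise, and a noise is always rougher than its Cameron--Martin space. Our main observation is that the optimal feedback nevertheless has exactly the regularity required. We prove it by the energy method for backward SPDEs \cite{Peng,DM}, in a Sobolev space of higher order than the usual assumptions on the coefficients allow.

\subsection{Analytic and probabilistic prerequisites}

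Let $M$ be a closed connected Riemannian manifold of dimension $d\geq1$, isometrically embedded in $\mathbb{R}^l$. The Riemannian and Euclidean distances are equivalent on $M$, and $\P$ carries the Wasserstein distance $W_2$. Let $\pr_x$ be the orthogonal projection onto $T_xM$ and let $E_1,\dots,E_l$ be the projections of the canonical basis. Vector fields act on functions as derivations, and $\sum_jE_j^2=\Delta$, see \cite[Chapter 3]{Hsu}.

We set $d_*=\lfloor d/2\rfloor+1$ and we fix an even integer $r\geq 2d+6$. The Sobolev space $H^j$ has the norm $\|u\|_j=\|(1-\Delta)^{j/2}u\|_{L^2}$. For vector fields, $-\Delta$ is replaced with the Hodge Laplacian $\Box$. For a sequence $z=(z^k)_k$ of functions we write $\|z\|_j^2=\sum_k\|z^k\|_j^2$. Recall that $H^{j+d_*}\subset\Cc^j$. In particular $H^{r-1}\subset\Cc^3$, and $H^{r-1}$ is an algebra.

We fix $T,\kappa,\varepsilon>0$ and let $N\in\mathbb{N}\cup\{\infty\}$. A \emph{basis} is a filtered probability space $(\Omega,(\F_t)_{t\le T},\mathbb{P})$ satisfying the usual conditions, together with $N$ independent $(\F_t)$-Brownian motions $W=(W^k)_k$. The filtration may be larger than that of $W$. The private randomness of a player lives on an independent filtered space $\Omega^1$, carrying at least an $\mathbb{R}^l$-valued Brownian motion $B$ and a uniform random variable known at time $0$. We write $\E_t=\E[\,\cdot\,|\F_t]$, on $\Omega$ and on $\Omega\times\Omega^1$.

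Unless otherwise stated, the constants $c,C>0$ depend only on $M,r,T,\kappa,\varepsilon$ and on the bounds in assumptions (H1) and (H2) below. \emph{They never depend on $N$}, on the basis or on the initial measure.

\subsection{A finite-dimensional model}

The mechanism is already visible on the system
$$
\d X_t=Y_t\d t+\varepsilon\d W_t,\qquad Y_t=\E_t[G(X_T)],
$$
where $G:\mathbb{R}\to\mathbb{R}$ is bounded. For $\varepsilon=0$ these are the characteristics of the Burgers equation, which may cross. For $\varepsilon>0$ and a bounded function $U(t,x)$, let $\Phi(U)(t,x)=\E[G(X_T)]$, where $X$ starts from $x$ at time $t$ and has drift $U$. Girsanov's theorem and Pinsker's inequality give
$$
\|\Phi(U)(t)-\Phi(U')(t)\|_\infty^2\leq\frac{\|G\|_\infty^2}{\varepsilon^2}\int_t^T\|U(s)-U'(s)\|_\infty^2\d s .
$$
Hence $\Phi$ has a unique fixed point, for any $T$. We shall establish an estimate of this type on $\P$.

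\subsection{Structure of the paper}

In Section \ref{S 2} we define the noise and the game. A player follows
\begin{equation}\label{state}
\circ\d X_t=\alpha_t\d t+\sqrt{2\kappa}\sum_{j=1}^lE_j(X_t)\circ\d B^j_t+\sum_{k=1}^N\sigma_k(X_t)\circ\d W^k_t ,
\end{equation}
where $\alpha$ is the control and the $\sigma_k$ are eigenfields of $\Box$ with $\|\sigma_k\|_{r-1}=\varepsilon$. Assumption (H1) requires smoothness in the state, together with convexity and standard growth of the Hamiltonian. Assumption (H2) requires Lipschitz dependence on the measure. Section \ref{S 3} contains the regularity theory of the value function. In Section \ref{S 4} we construct the shifted coupling and prove the main result.

\begin{thm}[Summary of Theorems \ref{main}, \ref{measurable} and \ref{nash}]
Let $T,\kappa,\varepsilon>0$ be arbitrary and assume \emph{(H1)} and \emph{(H2)}. There exists $N_0<\infty$ such that the following holds for $N_0\leq N\leq\infty$.
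\begin{enumerate}
\item For every $\mu_0\in\P$ and on every basis, the game has exactly one equilibrium. It is adapted to $W$, and two equilibria on the same basis satisfy
$$
\sup_{t\le T}\E\big[W_2^2(\mu_t,\nu_t)\big]\leq C\,W_2^2(\mu_0,\nu_0).
$$
\item The value function at equilibrium is $U(t,\mu_t)$, where $U:[0,T]\times\P\to H^r$ is deterministic and Lipschitz in the measure. The best-response iteration converges uniformly to $U$.
\item Every classical solution $(v^i)_{i\le n}$ of the Nash system with $n$ players satisfies
$$
\Big|v^i(t,x_1,\dots,x_n)-U\Big(t,\frac1n\sum_{j=1}^n\delta_{x_j}\Big)(x_i)\Big|\leq Cn^{-1/(d+4)} .
$$
\end{enumerate}
If $N=\infty$, then \emph{(H1)} alone implies the existence and the uniqueness in law of the equilibrium.
\end{thm}

Section \ref{S 5} is devoted to examples. Standard auxiliary proofs are gathered in the appendix.

The result has some limits. The proof needs $\kappa>0$ and does not cover local couplings. The threshold $N_0$ depends on the data, on $T$, on $\kappa$ and on $\varepsilon$. We do not study the differentiability of $U$ in the measure, nor the limit $\varepsilon\to0$.

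\section{The game as an SDE on the Wasserstein space}\label{S 2}

\subsection{The common noise}

Let $(e_k)_{k\ge1}$ be an $L^2$-orthonormal basis of vector fields with $(1+\Box)e_k=\lambda_ke_k$ and $1\le\lambda_1\leq\lambda_2\leq\cdots$. We set
$$
\sigma_k=\varepsilon\lambda_k^{-(r-1)/2}e_k ,
$$
so that $(\sigma_k/\varepsilon)_k$ is an orthonormal basis of $H^{r-1}(TM)$. In particular,
\begin{equation}\label{CM}
\Big\|\sum_k\theta^k\sigma_k\Big\|_{r-1}=\varepsilon|\theta|,\qquad\theta\in\ell^2 .
\end{equation}
The Sobolev embedding gives $\|\sigma_k\|_{\Cc^j}\leq C_j\lambda_k^{(j+d_*+1-r)/2}$. By Weyl's law, $\sum_k\lambda_k^{-a/2}<\infty$ for $a>d$. Since $r-3-2d_*>d$, we obtain
\begin{equation}\label{sum}
\sum_{k=1}^\infty\|\sigma_k\|_{\Cc^i}\|\sigma_k\|_{\Cc^j}<\infty\qquad\text{whenever } i+j\leq r+1 .
\end{equation}
Therefore the generator
$$
\A=\kappa\Delta+\frac12\sum_{k=1}^N\sigma_k^2
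$$
has coefficients bounded in $\Cc^r$, uniformly in $N$. Apart from $\alpha$, the coefficients of \eqref{state}, written in It\^o form in $\mathbb{R}^l$, are bounded and Lipschitz, uniformly in $N$.

Let $P_N$ be the orthogonal projection onto the span of $e_1,\dots,e_N$, and let $Q_N=\mathrm{Id}-P_N$. The Sobolev embedding also gives
\begin{equation}\label{eta}
\|Q_Nb\|_\infty\leq\eta_N\|b\|_{r-1},\qquad\eta_N=C\lambda_{N+1}^{-(r-1-d_*)/2}\underset{N\to\infty}{\longrightarrow}0,\qquad\eta_\infty=0 .
\end{equation}

\subsection{Flows of measures}

Let $(b_s)$ be a progressive process on a basis, with values in a bounded subset of $H^{r-1}(TM)$, and let $\mu_t$ be an $\F_t$-measurable element of $\P$. Solve \eqref{state} on $[t,T]$ with $\alpha_s=b_s(X_s)$, from an initial position with conditional law $\mu_t$. The continuous adapted process
$$
\mu_s=\mathrm{Law}(X_s\,|\,\F_T),\qquad s\in[t,T],
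$$
is called the \emph{flow with drift $b$}. It is the image of $\mu_t$ by the conditional transition kernel of \eqref{state}. Hence it does not depend on the realization of the initial position, and its restriction to $[s,T]$ is the flow started from $\mu_s$. It solves, in the sense of distributions,
$$
\d\mu_s=\big(\kappa\Delta\mu_s-\mathrm{div}(\mu_sb_s)\big)\d s-\sum_{k=1}^N\mathrm{div}(\mu_s\sigma_k)\circ\d W^k_s .
$$

\begin{prop}[Synchronous coupling]\label{P flow}
Two flows $\mu,\mu'$ on the same basis, with drifts $b,b'$, satisfy
\begin{equation}\label{forward}
\E_t\big[W_2^2(\mu_s,\mu'_s)\big]\leq C\Big(W_2^2(\mu_t,\mu'_t)+\E_t\int_t^s\|b_a-b'_a\|_\infty^2\d a\Big),\qquad t\le s\le T,
\end{equation}
where $C$ also depends on the bound on $\|b\|_{r-1}$.
\end{prop}

\begin{proof}
Choose $(X_t,X'_t)$ according to a measurable selection of optimal couplings, and use the same $B$ for both particles. By It\^o's formula, the drift of $|X_s-X'_s|^2$ is at most $C|X_s-X'_s|^2+\|b_s-b'_s\|_\infty^2$. Gr\"onwall's lemma concludes the proof.
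\end{proof}

By \eqref{forward} and Picard iteration, there is also a unique flow with drift $b_s(\mu_s)$ whenever $b_s(\cdot):\P\to H^{r-1}(TM)$ is progressive, uniformly bounded and uniformly Lipschitz.

\medskip
\noindent\textbf{Shifts.} Let $\theta=(\theta^k)_{k\le N}$ be progressive and bounded in $\ell^2$. Set
\begin{equation}\label{shift}
W'=W+\int_0^\cdot\theta_s\d s,\qquad\frac{\d\mathbb{P}'}{\d\mathbb{P}}=\exp\Big(-\int_0^T\theta_s\cdot\d W_s-\frac12\int_0^T|\theta_s|^2\d s\Big).
\end{equation}
By Girsanov's theorem, $(\mathbb{P}',W')$ is a basis with the same filtration. We call it the \emph{basis shifted by $\theta$}. The shift does not change conditional laws given $\F_T$. Consequently, a flow with drift $b$ becomes, on the shifted basis, a flow with drift $b-\sum_k\theta^k\sigma_k$.

\subsection{Equilibria}

The data of the game are a Hamiltonian $\Ha:TM\times\P\to\mathbb{R}$ and a terminal cost $g:M\times\P\to\mathbb{R}$. We denote by $\nabla_x\Ha(x,p,\mu)$ the derivative in $x$ when $p$ is moved by parallel transport.

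\begin{itemize}
\item[(H1)] The maps $\Ha$ and $g$ are Borel. Uniformly in $\mu$, the function $g(\cdot,\mu)$ is bounded in $\Cc^r(M)$, the function $\Ha(\cdot,\cdot,\mu)$ is bounded in $\Cc^{r+1}(\{|p|\leq R\})$ for every $R$, and
$$
0\leq\partial_p^2\Ha\leq C\,\mathrm{Id},\qquad|\nabla_x\Ha|\leq C(1+|p|).
$$
\item[(H2)] The maps $\mu\mapsto g(\cdot,\mu)\in\Cc^r(M)$ and $\mu\mapsto\Ha(\cdot,\cdot,\mu)\in\Cc^r(\{|p|\leq R\})$ are Lipschitz for $W_2$, for every $R$.
\end{itemize}

Assumption (H1) is always in force. The running cost is
$$
L(x,a,\mu)=\sup_{p\in T_xM}\{-\langle a,p\rangle-\Ha(x,p,\mu)\}\in(-\infty,\infty],
$$
which is bounded from below. A pair $(X,\alpha)$ of progressive processes on $\Omega\times\Omega^1$ is \emph{admissible} if $\alpha_t\in T_{X_t}M$, $\E\int|\alpha_t|\d t<\infty$ and \eqref{state} holds.

\begin{defi}
Let $\mu_0\in\P$ and let $X_0$ be an initial position on $\Omega^1$ with law $\mu_0$. An \emph{equilibrium} on a basis is a continuous adapted $\P$-valued process $(\mu_t)_{t\le T}$ such that $\mu_t=\mathrm{Law}(X_t|\F_T)$ for some pair $(X,\alpha)$ which minimizes
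$$
J(X,\alpha)=\E\Big[\int_0^TL(X_t,\alpha_t,\mu_t)\d t+g(X_T,\mu_T)\Big]
$$
among the admissible pairs starting from $X_0$.
\end{defi}

As for the weak equilibria of \cite{CDL}, we do not require $\mu$ to be adapted to $W$.

For $u\in H^r$ we write
$$
\hh(u,\mu)=\Ha(\cdot,\nabla u,\mu),\qquad\bb(u,\mu)=-\partial_p\Ha(\cdot,\nabla u,\mu).
$$
Moser's composition estimate \cite[Chapter 13]{Taylor} gives
\begin{equation}\label{moser}
\|\hh(u,\mu)\|_{r-1}+\|\bb(u,\mu)\|_{r-1}\leq C_R(1+\|u\|_r)\qquad\text{if }\|\nabla u\|_\infty\leq R .
\end{equation}
The same estimate, the mean value formula and the algebra property of $H^{r-1}$ give, for $\|u\|_r,\|u'\|_r\leq R$,
\begin{equation}\label{lip}
\|\hh(u,\mu)-\hh(u',\mu')\|_{r-1}+\|\bb(u,\mu)-\bb(u',\mu')\|_{r-1}\leq C_R\big(\|u-u'\|_r+W_2(\mu,\mu')\big).
\end{equation}
Assumption (H2) is needed in \eqref{lip} only when $\mu\neq\mu'$.

\section{Backward stochastic calculus}\label{S 3}

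\subsection{Coercivity at the Cameron--Martin regularity}

For a sequence of functions $z=(z^k)_{k\le N}$, let
$$
\B z=\sum_{k=1}^N\langle\sigma_k,\nabla z^k\rangle .
$$
This is the It\^o--Wentzell term in the equation of the value function. We need to estimate it in $H^{r-1}$. The Cauchy--Schwarz inequality in $k$ is not sufficient, since $\sum_{k\le N}\|\sigma_k\|_{r-1}^2=\varepsilon^2N$. We use the orthogonality of the $\sigma_k$ instead.

\begin{lem}\label{L bessel}
Let $(\phi_k)$ be functions on $M$ such that $\|\sum_k\theta^k\phi_k\|_0\leq|\theta|$ for every finite sequence $\theta$. Then, for every finite sequence $\psi=(\psi_k)$ in $H^{d_*}$,
$$
\Big\|\sum_k\phi_k\psi_k\Big\|_0\leq C\|\psi\|_{d_*}.
$$
\end{lem}

\begin{proof}
Let $(f_a)_a$ be an orthonormal basis of $H^{d_*}$. Fix $x$ and apply the Sobolev inequality to the function $y\mapsto\sum_k\phi_k(x)\psi_k(y)$ at the point $y=x$. This gives
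$$
\Big|\sum_k\phi_k(x)\psi_k(x)\Big|^2\leq C\Big\|\sum_k\phi_k(x)\psi_k\Big\|_{d_*}^2=C\sum_a\Big|\sum_k\phi_k(x)\langle\psi_k,f_a\rangle_{d_*}\Big|^2 .
$$
The integral in $x$ of the right-hand side is at most $C\sum_{a,k}\langle\psi_k,f_a\rangle_{d_*}^2=C\|\psi\|_{d_*}^2$.
\end{proof}

Let $\DD=(1-\Delta)^{r/2}$. It is a differential operator because $r$ is even.

\begin{lem}\label{L comm}
Uniformly in $N$,
\begin{equation}\label{comm}
\|\DD\A u-\A\DD u\|_{-1}\leq C\|u\|_r,\qquad\|\DD\B z-\B\DD z\|_{-1}\leq C\|z\|_{r-1}.
\end{equation}
Consequently, $\|\A u\|_{r-1}\leq C\|u\|_{r+1}$ and $\|\B z\|_{r-1}\leq C\|z\|_r$.
\end{lem}

\begin{proof}
The commutator of $\DD$ and $\A$ is a differential operator of order $r+1$. By \eqref{sum}, its coefficients are bounded, and those of order $r+1$ are bounded in $\Cc^1$. This proves the first estimate.

For the second one, we may assume by density that $z$ is a finite sequence of smooth functions. Write $\sigma_k=\sum_a\sigma_k^aE_a$, where the $\sigma_k^a$ are the coordinates of $\sigma_k$ in $\mathbb{R}^l$. Let $D^j$ stand for any smooth differential operator of order at most $j$ which does not depend on $k$ or $N$. By the Leibniz rule, $\DD\B z-\B\DD z$ is a fixed finite sum of terms
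$$
S_{i,j}=\sum_k(D^j\sigma_k^a)(D^iz^k),\qquad i,j\leq r,\quad i+j\leq r+1 .
$$
If $i=r$, then $j\le1$, and pulling one derivative out of the product writes the term as a sum of terms $D^1S_{r-1,1}$ and $S_{r-1,2}$. If $j=r$, we obtain in the same way terms $D^1S_{1,r-1}$ and $S_{2,r-1}$. It is therefore enough to show that
$$
\|S_{i,j}\|_0\leq C\|z\|_{r-1}\qquad\text{for } i,j\leq r-1,\quad i+j\leq r+1 .
$$
If $j\leq d_*+1$, then $\sum_k\|\sigma_k\|_{\Cc^j}^2<\infty$ by \eqref{sum}, and the Cauchy--Schwarz inequality gives $\|S_{i,j}\|_0\leq C\|z\|_i$. If $j\geq d_*+2$, then $i+d_*\leq r-1$. Since $j\leq r-1$, identity \eqref{CM} gives $\|\sum_k\theta^kD^j\sigma_k^a\|_0\leq C|\theta|$. Lemma \ref{L bessel} then yields $\|S_{i,j}\|_0\leq C\|z\|_{i+d_*}$. This proves \eqref{comm}.

The last assertion follows from \eqref{comm} and from the bounds $\|\A u\|_{-1}\leq C\|u\|_1$ and $\|\B z\|_{-1}\leq C\|z\|_0$, which come from an integration by parts and \eqref{sum}.
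\end{proof}

\begin{prop}[Coercivity]\label{P coerc}
There exists $\Gamma>0$, independent of $N$, such that the scalar product $(u,w)_*=\langle u,w\rangle_r+\Gamma\langle u,w\rangle_0$ and its norm $|\cdot|_*$ satisfy
\begin{equation}\label{coerc}
2(u,\A u+\B z)_*-|z|_*^2\leq-c\big(\|u\|_{r+1}^2+\|z\|_r^2\big)+C\|u\|_r^2
\end{equation}
for all $u\in H^{r+1}$ and $z\in\ell^2(H^r)$.
\end{prop}

\begin{proof}
We begin in $L^2$. For $u\in H^1$ and $z\in\ell^2(L^2)$, an integration by parts and \eqref{sum} give
$$
2\langle u,\A u+\B z\rangle_0-\|z\|_0^2\leq-2\kappa\|\nabla u\|_0^2-\sum_k\|\sigma_ku+z^k\|_0^2+C\|u\|_0\big(\|u\|_1+\|z\|_0\big).
$$
Moreover $\|z\|_0^2\leq2\sum_k\|\sigma_ku+z^k\|_0^2+C\|\nabla u\|_0^2$. Since $\kappa>0$, Young's inequality yields
\begin{equation}\label{coerc0}
2\langle u,\A u+\B z\rangle_0-\|z\|_0^2\leq-c\big(\|u\|_1^2+\|z\|_0^2\big)+C\|u\|_0^2 .
\end{equation}
Now apply \eqref{coerc0} to $(\DD u,\DD z)$ and use \eqref{comm}:
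$$
2\langle u,\A u+\B z\rangle_r-\|z\|_r^2\leq-c\big(\|u\|_{r+1}^2+\|z\|_r^2\big)+C\|u\|_{r+1}\big(\|u\|_r+\|z\|_{r-1}\big).
$$
By Young's inequality and the interpolation inequality $\|z\|_{r-1}^2\leq\delta\|z\|_r^2+C_\delta\|z\|_0^2$, the right-hand side is at most
$$
-\frac c2\big(\|u\|_{r+1}^2+\|z\|_r^2\big)+C\|u\|_r^2+C\|z\|_0^2 .
$$
Adding $\Gamma$ times \eqref{coerc0}, with $\Gamma$ large, removes the last term.
\end{proof}

\subsection{Linear backward equations}

Let $\xi\in L^2(\Omega,\F_T;H^r)$ and let $F\in L^2(\Omega\times[t_0,T];H^{r-1})$ be progressive. We consider the equation
\begin{equation}\label{linear}
u_t=\xi+\int_t^T(\A u_s+\B z_s+F_s)\d s-(\M_T-\M_t),\qquad z^k_s=\frac{\d\langle\M,W^k\rangle_s}{\d s}.
\end{equation}

\begin{defi}
A \emph{solution} of \eqref{linear} is an adapted c\`adl\`ag $H^r$-valued process $u$, with $\E\sup_t\|u_t\|_r^2<\infty$ and $\int\|u_t\|_{r+1}^2\d t<\infty$ almost surely, such that \eqref{linear} holds in $H^{r-1}$ for some locally square integrable $H^r$-valued martingale $\M$.
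\end{defi}

Once \eqref{coerc} is known, the next two statements follow from standard arguments. They are proved in Appendix \ref{App}.

\begin{prop}\label{P linear}
Equation \eqref{linear} has a unique solution. There exists $C_1\ge1$, independent of $N$, such that for $t\leq t'\leq T$,
\begin{equation}\label{energy}
\|u_t\|_r^2+\E_t\int_t^{t'}\big(\|u_s\|_{r+1}^2+\|z_s\|_r^2\big)\d s\leq C_1\,\E_t\Big[\|u_{t'}\|_r^2+\int_t^{t'}\|F_s\|_{r-1}^2\d s\Big].
\end{equation}
\end{prop}

\begin{lem}[It\^o--Wentzell formula]\label{L IW}
If $u$ solves \eqref{linear} and $(X,\alpha)$ is admissible, then
$$
u_s(X_s)-\int_{t_0}^s\big(\langle\alpha_a,\nabla u_a(X_a)\rangle-F_a(X_a)\big)\d a
$$
is a local martingale.
\end{lem}

\subsection{The value function}

Let $(\mu_t)_{t_0\le t\le T}$ be any continuous adapted $\P$-valued process. The stochastic Hamilton--Jacobi equation associated with $\mu$ is
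\begin{equation}\label{HJ}
\text{equation \eqref{linear} with}\quad\xi=g(\cdot,\mu_T),\qquad F_s=-\hh(u_s,\mu_s).
\end{equation}

\begin{thm}\label{T value}
Equation \eqref{HJ} has a unique solution which is bounded in $H^r$. There are constants $A$ and $A'$, independent of $N$ and of $\mu$, such that almost surely
\begin{equation}\label{bound}
\|u_t\|_r\leq A,\qquad\|\bb(u_t,\mu_t)\|_{r-1}\leq A',\qquad t\in[t_0,T].
\end{equation}
\end{thm}

We call $u$ the \emph{value} of $\mu$. We choose $A'$ so that $\|\bb(u,\nu)\|_{r-1}\le A'$ for all $\nu\in\P$ and all $\|u\|_r\le A$.

\begin{proof}
Uniqueness follows from \eqref{energy}, \eqref{lip} and Gr\"onwall's lemma. We first prove an a priori bound. Assume that $u$ solves \eqref{HJ} on $[t_1,T]$ and that $\|u_t\|_r\leq R$ there.

\smallskip
\noindent\emph{Step 1: a gradient bound independent of $R$.} Let $\ell(t)$ be the essential supremum of $\sup_{s\geq t}\|\nabla u_s\|_\infty$. Fix $t\ge t_1$ and $x,y\in M$. Let $X$ solve \eqref{state} from $x$ at time $t$, with the control $\alpha_s=\bb(u_s,\mu_s)(X_s)$. Let $Y$ solve it from $y$, with the same noises and the control $\pr_{Y_s}\alpha_s$.

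The vector $\alpha_s-\pr_{Y_s}\alpha_s$ is normal to $M$ at $Y_s$ and has norm at most $C_R|X_s-Y_s|$. The component of $X_s-Y_s$ normal to $M$ at $Y_s$ has norm at most $C|X_s-Y_s|^2$. Hence
$$
|\langle X_s-Y_s,\alpha_s-\pr_{Y_s}\alpha_s\rangle|\leq C_R|X_s-Y_s|^3 .
$$
It\^o's formula and Gr\"onwall's lemma give first $\E_t|X_s-Y_s|^3\leq C_R|x-y|^3$, and then
\begin{equation}\label{XY}
\E_t|X_s-Y_s|^2\leq C|x-y|^2+C_R|x-y|^3,
\end{equation}
where $C$ does not depend on $R$.

By Lemma \ref{L IW}, the bounded process $u_s(Y_s)-u_s(X_s)$ has drift $\Theta_s(Y_s)-\Theta_s(X_s)$, where
$$
\Theta_s(\cdot)=\Ha(\cdot,\nabla u_s(\cdot),\mu_s)+\langle\alpha_s,\nabla u_s(\cdot)\rangle_{\mathbb{R}^l}.
$$
We have $\|\Theta_s\|_{\Cc^2}\leq C_R$. At the point $X_s$, the vector $\alpha_s$ is tangent and equals $-\partial_p\Ha$. Hence the second derivatives of $u_s$ cancel in $\nabla\Theta_s(X_s)$, and $\nabla\Theta_s(X_s)=\nabla_x\Ha(X_s,\nabla u_s(X_s),\mu_s)$. Thus, by (H1),
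$$
|u_t(y)-u_t(x)|\leq\E_t\Big[C|X_T-Y_T|+\int_t^T\big(C(1+\ell(s))|X_s-Y_s|+C_R|X_s-Y_s|^2\big)\d s\Big].
$$
After inserting \eqref{XY}, we obtain a bound which holds almost surely for all $x,y$ at once, by continuity. Divide it by $|x-y|$ and let $y\to x$. The terms containing $C_R$ disappear, and $\ell(t)\leq C+C\int_t^T\ell(s)\d s$. Therefore $\ell\leq C$, independently of $R$.

\smallskip
\noindent\emph{Step 2: a Sobolev bound independent of $R$.} By Step 1 and \eqref{moser}, we have $\|F_s\|_{r-1}\leq C(1+\|u_s\|_r)$. Estimate \eqref{energy} and Gr\"onwall's lemma give $\|u_t\|_r\leq A$ on $[t_1,T]$, where $A$ does not depend on $R$, $t_1$, $N$ or $\mu$.

\smallskip
\noindent\emph{Step 3: existence.} Set $R^2=C_1(A^2+1)$ and let $\pi_R$ be the projection onto the ball of radius $R$ in $H^r$. The map $u\mapsto\hh(\pi_Ru,\mu_s)$ is bounded and Lipschitz from $H^r$ to $H^{r-1}$. By Proposition \ref{P linear} and Picard iteration, equation \eqref{linear} with $\xi=g(\cdot,\mu_T)$ and $F_s=-\hh(\pi_Ru_s,\mu_s)$ has a solution $u$ on $[t_0,T]$.

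Suppose that $\|u_t\|_r\leq A$ on $[t_1,T]$, which is true for $t_1=T$. By \eqref{energy}, we have
$$
\|u_t\|_r^2\leq C_1(A^2+C_R\delta)\leq R^2\qquad\text{for } t\in[t_1-\delta,t_1],\quad\delta=1/C_R .
$$
Hence $u$ solves \eqref{HJ} on $[t_1-\delta,T]$, and Step 2 gives $\|u_t\|_r\leq A$ there. Finitely many steps cover $[t_0,T]$. The second bound in \eqref{bound} follows from \eqref{moser}.
\end{proof}

\begin{coro}\label{C verif}
A continuous adapted process $\mu$ starting from $\mu_0$, with value $u$, is an equilibrium if and only if it is the flow with drift $\bb(u_t,\mu_t)$.
\end{coro}

\begin{proof}
Let $(X,\alpha)$ be admissible and set $p_t=\nabla u_t(X_t)$. The local martingale of Lemma \ref{L IW} is a martingale, because $u$ is bounded in $\Cc^1$ and $\alpha$ is integrable. Hence
$$
J(X,\alpha)=\E[u_0(X_0)]+\E\int_0^T\big(L(X_t,\alpha_t,\mu_t)+\Ha(X_t,p_t,\mu_t)+\langle\alpha_t,p_t\rangle\big)\d t .
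$$
Since $\Ha$ is convex and differentiable in $p$, the integrand is nonnegative and vanishes exactly when $\alpha_t=\bb(u_t,\mu_t)(X_t)$. This feedback is Lipschitz in space, so it defines the unique optimal pair.
\end{proof}

\section{The shifted coupling and its consequences}\label{S 4}

\subsection{Stability of the value under a shift}

\begin{prop}\label{P stab}
Let $\mu,\mu'$ be continuous adapted $\P$-valued processes, and let $\theta$ be progressive with $|\theta|\leq2A'/\varepsilon$. Let $u$ be the value of $\mu$, and let $u'$ be the value of $\mu'$ on the basis shifted by $\theta$. If \emph{(H2)} holds, or if $\mu=\mu'$, then
\begin{equation}\label{stab}
\|u_t-u'_t\|_r^2\leq C\,\E_t\Big[W_2^2(\mu_T,\mu'_T)+\int_t^T\big(W_2^2(\mu_s,\mu'_s)+|\theta_s|^2\big)\d s\Big].
\end{equation}
\end{prop}

\begin{proof}
Fix $t$, and let $\Z$ solve $\d\Z_s=-\Z_s\theta_s\cdot\d W_s$ with $\Z_t=1$. Since $\theta$ is bounded, $\E\sup_s\Z_s^2<\infty$ and $\Z_s|\theta_s|\leq|\theta_s|+C|\Z_s-1|$. It\^o's isometry and Gr\"onwall's lemma give
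\begin{equation}\label{Z}
\E_t|\Z_s-1|^2\leq C\,\E_t\int_t^T|\theta_a|^2\d a .
\end{equation}

We claim that $\Z u'$ solves a linear equation on the original basis. Let $\M'$ and $z'$ be associated with $u'$. The product rule gives
$$
\d(\Z_su'_s)=-\Z_s\big(\A u'_s+\B z'_s-\hh(u'_s,\mu'_s)\big)\d s+\d\tilde\M_s,
$$
where
$$
\d\tilde\M_s=\Z_s\Big(\d\M'_s-\sum_k\theta^k_sz_s'^k\d s\Big)-\Z_su'_{s-}\,\theta_s\cdot\d W_s .
$$
By Girsanov's theorem, $\tilde\M$ is a $\mathbb{P}$-local martingale. It is locally square integrable because the jumps of $u'$ are bounded. Its brackets with $W$ have densities $\tilde z^k=\Z(z'^k-\theta^ku')$. Setting $h=\sum_k\theta^k\sigma_k$, we get
$$
\Z\,\B z'=\B\tilde z+\Z\langle h,\nabla u'\rangle .
$$
Therefore $w=u-\Z u'$ solves \eqref{linear} on $[t,T]$, with
$$
\xi=g(\cdot,\mu_T)-\Z_T\,g(\cdot,\mu'_T),\qquad F=-\hh(u,\mu)+\Z\,\hh(u',\mu')-\Z\langle h,\nabla u'\rangle .
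$$
By \eqref{CM} and \eqref{bound}, we have $\|\langle h,\nabla u'\rangle\|_{r-1}\leq C|\theta|$ and $\|u-u'\|_r\leq\|w\|_r+A|\Z-1|$. With \eqref{moser} and \eqref{lip}, this yields
$$
\|\xi\|_r\leq C\big(W_2(\mu_T,\mu'_T)+|\Z_T-1|\big),\qquad\|F\|_{r-1}\leq C\big(\|w\|_r+W_2(\mu,\mu')+|\Z-1|+|\theta|\big).
$$
Apply \eqref{energy} on $[s,T]$ and take $\E_t$. Then use \eqref{Z} and Gr\"onwall's lemma for the function $s\mapsto\E_t\|w_s\|_r^2$. Since $w_t=u_t-u'_t$, we obtain \eqref{stab}.
\end{proof}

\subsection{The best-response map}

In this subsection and the next one we assume (H2). Let $\Lambda:[0,T]\to[1,\infty)$ be nonincreasing. We denote by $\U_\Lambda$ the set of Borel maps $U:[0,T]\times\P\to H^r$ such that
$$
\|U(t,\mu)\|_r\leq A,\qquad\|U(t,\mu)-U(t,\nu)\|_r^2\leq\Lambda(t)\,W_2^2(\mu,\nu).
$$
It is complete for the uniform norm. For $U\in\U_\Lambda$ we set $b_U(t,\mu)=\bb(U(t,\mu),\mu)$. The flow with drift $b_U(s,\mu_s)$ is called the \emph{$U$-flow}.

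\begin{lem}\label{L Phi}
For every $U\in\U_\Lambda$ there is a Borel map $\Phi(U):[0,T]\times\P\to H^r$, bounded by $A$, with the following property. On any basis, the value $u$ of a $U$-flow $(\mu_s)_{s\geq t}$, started from any $\F_t$-measurable measure, satisfies $u_s=\Phi(U)(s,\mu_s)$ almost surely, for every $s\geq t$.
\end{lem}

\begin{proof}
Suppose first that $\mu_t=\mu$ is deterministic. The flow and its value can be constructed in the filtration generated by the increments of $W$ after $t$. The martingales of this filtration are stochastic integrals, so they remain martingales in $(\F_s)$. By uniqueness, $u_t$ is deterministic and does not depend on the basis. We call it $\Phi(U)(t,\mu)$.

By \eqref{forward}, Gr\"onwall's lemma and \eqref{stab} with $\theta=0$, the values of two $U$-flows on the same basis satisfy
$$
\|u_t-u'_t\|_r\leq C_\Lambda W_2(\mu_t,\mu'_t)\qquad\text{almost surely}.
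$$
In particular, $\Phi(U)(t,\cdot)$ is Lipschitz. Letting $\mu'_t$ run through a countable dense subset of $\P$, we obtain $u_t=\Phi(U)(t,\mu_t)$ for a random $\mu_t$. The same argument applies at any time $s\ge t$.

Finally, take expectations in \eqref{HJ} between $t$ and $s$. Lemma \ref{L comm}, estimate \eqref{energy} and the bound $\E[W_2^2(\mu_s,\mu)]\leq C(s-t)$ give $\|\Phi(U)(t,\mu)-\Phi(U)(s,\mu)\|_{r-1}\leq C_\Lambda\sqrt{s-t}$. Thus $\Phi(U)$ is continuous with values in $H^{r-1}$, and hence Borel with values in $H^r$.
\end{proof}

The field $b_{\Phi(U)}$ is the best response of one player when all the others use the feedback $b_U$. The next estimate contains existence, uniqueness and stability at once.

\begin{prop}[Shifted coupling]\label{P key}
There exists $C_0\geq1$, independent of $N$ and of $\Lambda$, with the following property. Assume that
\begin{equation}\label{cond}
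\eta_N^2\,\Lambda(0)\leq1,
\end{equation}
and let $U\in\U_\Lambda$. Let $(\mu_s)_{s\ge t}$ be a flow with value $u$, whose drift satisfies $\|b_s\|_{r-1}\leq A'$. Then, for every $\F_t$-measurable $\nu\in\P$,
\begin{equation}\label{key}
\|u_t-\Phi(U)(t,\nu)\|_r^2\leq C_0\Big(1+\int_t^T\Lambda(s)\d s\Big)W_2^2(\mu_t,\nu)+C_0\,\E_t\int_t^T\|b_s-b_U(s,\mu_s)\|_{r-1}^2\d s .
\end{equation}
\end{prop}

\begin{proof}
Let $\mu'$ be the flow started from $\nu$ at time $t$ with drift
$$
P_Nb_s+Q_Nb_U(s,\mu'_s).
$$
Define $\theta_s$, for $s\ge t$, by
$$
\sum_{k=1}^N\theta^k_s\sigma_k=P_N\big(b_s-b_U(s,\mu'_s)\big),
$$
and set $\theta_s=0$ for $s<t$. By \eqref{CM}, $|\theta_s|\leq\varepsilon^{-1}\|b_s-b_U(s,\mu'_s)\|_{r-1}\leq2A'/\varepsilon$. On the basis shifted by $\theta$, the process $\mu'$ is a $U$-flow. By Lemma \ref{L Phi}, its value on that basis satisfies $u'_t=\Phi(U)(t,\nu)$.

Set $D_s=W_2^2(\mu_s,\mu'_s)$ and $G_s=\|b_s-b_U(s,\mu_s)\|_{r-1}^2$. By \eqref{lip} and since $\Lambda\geq1$,
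\begin{equation}\label{gap}
\|b_s-b_U(s,\mu'_s)\|_{r-1}^2\leq C\big(G_s+\Lambda(s)D_s\big).
\end{equation}
On the original basis, the drifts of $\mu$ and $\mu'$ differ by $Q_N(b_s-b_U(s,\mu'_s))$. Hence \eqref{forward}, \eqref{eta} and \eqref{gap} give
$$
\E_t[D_s]\leq C\Big(D_t+\eta_N^2\,\E_t\int_t^s\big(G_a+\Lambda(a)D_a\big)\d a\Big).
$$
By \eqref{cond} and Gr\"onwall's lemma,
\begin{equation}\label{D}
\E_t[D_s]\leq C\Big(D_t+\eta_N^2\,\E_t\int_t^TG_a\d a\Big),
\end{equation}
with a constant which does not depend on $\Lambda$. We now apply Proposition \ref{P stab}, then \eqref{gap} and \eqref{D}:
\begin{align*}
\|u_t-u'_t\|_r^2&\leq C\,\E_t\Big[D_T+\int_t^T\big(G_s+\Lambda(s)D_s\big)\d s\Big]\\
&\leq C\Big(1+\int_t^T\Lambda(s)\d s\Big)\Big(D_t+\eta_N^2\,\E_t\int_t^TG_s\d s\Big)+C\,\E_t\int_t^TG_s\d s .
\end{align*}
Since $\eta_N^2\big(1+\int_t^T\Lambda(s)\d s\big)\leq1+T$, the result follows.
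\end{proof}

\begin{rem}
The synchronous coupling corresponds to $\theta=0$. It produces in \eqref{key} a factor which grows exponentially with the Lipschitz constant of $U$, so that this constant can be controlled only for short times. The shift makes the dependence on $\Lambda$ linear.
\end{rem}

\subsection{Existence and uniqueness of the equilibrium}

We now choose
\begin{equation}\label{Lambda}
\Lambda(t)=C_0e^{C_0(T-t)},\qquad\text{so that}\qquad C_0\Big(1+\int_t^T\Lambda(s)\d s\Big)=\Lambda(t).
\end{equation}
Since $C_0$ does not depend on $N$ and $\eta_N\to0$, there exists $N_0<\infty$ such that \eqref{cond} holds for all $N\geq N_0$.

\begin{thm}\label{main}
Assume \emph{(H1)} and \emph{(H2)}, and let $N_0\leq N\leq\infty$.
\begin{enumerate}
\item The map $\Phi$ sends $\U_\Lambda$ into itself and has a unique fixed point $U$. For every $V\in\U_\Lambda$,
$$
\sup_{t,\mu}\|\Phi^j(V)(t,\mu)-U(t,\mu)\|_r^2\leq4A^2\,\frac{(CT)^j}{j!}.
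$$
\item On every basis and for every $\mu_0\in\P$, the $U$-flow started from $\mu_0$ is the unique equilibrium. It is adapted to $W$, and its value is $U(t,\mu_t)$.
\item Two $U$-flows on the same basis satisfy $\E_t[W_2^2(\mu_s,\nu_s)]\leq C\,W_2^2(\mu_t,\nu_t)$ for $t\leq s\leq T$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $V\in\U_\Lambda$. Apply \eqref{key} with the field $V$ to a $V$-flow, with $\mu_t$ and $\nu$ deterministic. The last term vanishes, and \eqref{Lambda} shows that $\Phi(V)\in\U_\Lambda$. Next apply \eqref{key} with another field $V'\in\U_\Lambda$ to a $V$-flow, with $\nu=\mu_t$. By \eqref{lip},
$$
\sup_\mu\|\Phi(V)(t,\mu)-\Phi(V')(t,\mu)\|_r^2\leq C\int_t^T\sup_\mu\|V(s,\mu)-V'(s,\mu)\|_r^2\d s .
$$
Iterating this inequality shows that a power of $\Phi$ is a contraction, and proves (1).

By Lemma \ref{L Phi}, the value of the $U$-flow is $u_t=\Phi(U)(t,\mu_t)=U(t,\mu_t)$. Its drift is therefore $\bb(u_t,\mu_t)$, and it is an equilibrium by Corollary \ref{C verif}. It is adapted to $W$ because it is obtained by Picard iteration.

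Conversely, let $\mu$ be any equilibrium, with value $u$. By Corollary \ref{C verif}, it is a flow with drift $b_s=\bb(u_s,\mu_s)$, and $\|b_s\|_{r-1}\le A'$. Apply \eqref{key} with $\nu=\mu_t$, use \eqref{lip} and take expectations:
$$
\E\|u_t-U(t,\mu_t)\|_r^2\leq C\int_t^T\E\|u_s-U(s,\mu_s)\|_r^2\d s .
$$
By Gr\"onwall's lemma, $u_t=U(t,\mu_t)$ almost surely for every $t$. Thus $\mu$ is the $U$-flow, which proves (2). Point (3) follows from \eqref{forward}, \eqref{lip} and Gr\"onwall's lemma.
\end{proof}

In the terminology of \cite{CD}, the function $(t,x,\mu)\mapsto U(t,\mu)(x)$ is the \emph{master field} of the game.

\subsection{The case of measurable costs}

When $N=\infty$, the whole drift can be absorbed in the noise. No continuity in the measure is then needed.

\begin{thm}\label{measurable}
Assume \emph{(H1)} only, and let $N=\infty$. For every $\mu_0\in\P$ there exists an equilibrium on some basis. The law of $(\mu,W)$ is the same for all equilibria starting from $\mu_0$.
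\end{thm}

\begin{proof}
Take a basis $(\mathbb{Q},\tilde W)$ and let $\mu$ be the flow with drift $0$ started from $\mu_0$. Let $\mathscr{B}$ be the set of progressive processes $b$ with $\|b_t\|_{r-1}\leq A'$. For $b\in\mathscr{B}$, write $b=\sum_k\theta^k\sigma_k$ and let $(\mathbb{P}^b,W^b)$ be the basis shifted by $-\theta$. On this basis, $\mu$ is the flow with drift $b$. Let $u^b$ be its value there, and set $\Psi(b)_t=\bb(u^b_t,\mu_t)$. By \eqref{bound}, $\Psi$ maps $\mathscr{B}$ into itself.

The basis associated with $b'$ is obtained from that of $b$ by the shift $\theta-\theta'$. We apply Proposition \ref{P stab} with $\mu=\mu'$, together with \eqref{lip} and \eqref{CM}:
$$
\|\Psi(b)_t-\Psi(b')_t\|_{r-1}^2\leq C\,\E^{\mathbb{P}^b}_t\int_t^T\|b_s-b'_s\|_{r-1}^2\d s .
$$
All the measures $\mathbb{P}^b$ are equivalent. Hence, for $\beta$ large, $\Psi$ is a contraction for the norm $\operatorname{ess\,sup}_{t,\omega}e^{\beta t}\|b_t\|_{r-1}$. Let $b^*$ be its unique fixed point. By Corollary \ref{C verif}, $\mu$ is an equilibrium on $(\mathbb{P}^{b^*},W^{b^*})$.

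If $b$ is adapted to $\tilde W$, then so is the density process of $\mathbb{P}^b$. The $\mathbb{P}^b$-martingales of the filtration of $\tilde W$ then remain martingales in $(\F_t)$, so $u^b$ may be constructed in the smaller filtration. By induction, the iterates $\Psi^j(0)$, and hence $b^*$, are functionals of $\tilde W$ which do not depend on the basis. So the law of $(\mu,W^{b^*})$ under $\mathbb{P}^{b^*}$ does not depend on the basis $(\mathbb{Q},\tilde W)$.

Finally, let $\mu$ be any equilibrium on a basis $(\mathbb{P},W)$, with drift $b=\bb(u,\mu)=\sum_k\theta^k\sigma_k$. Let $(\mathbb{Q},\tilde W)$ be this basis shifted by $\theta$. There $\mu$ is the flow with drift $0$, and $(\mathbb{P}^b,W^b)=(\mathbb{P},W)$. Thus $\Psi(b)=b$, that is, $b=b^*$.
\end{proof}

\subsection{Convergence of the Nash equilibria}

For $n\ge2$ and $\mathbf{x}\in M^n$, let
$$
\mm_{\mathbf{x}}=\frac1n\sum_{j}\delta_{x_j},\qquad\mm^i_{\mathbf{x}}=\frac1{n-1}\sum_{j\neq i}\delta_{x_j},\qquad\mathcal{L}=\kappa\sum_{j=1}^n\Delta_{x_j}+\frac12\sum_{k=1}^N\Big(\sum_{j=1}^n\langle\sigma_k(x_j),\nabla_{x_j}\rangle\Big)^2 .
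$$
Note that $W_2^2(\mm_{\mathbf{x}},\mm^i_{\mathbf{x}})\leq C/n$. In the game with $n$ players, player $i$ follows \eqref{state} with a private Brownian motion $B^i$, and pays the costs $L$ and $g$ evaluated at $\mm^i$. As in \cite{CDLL}, the closed-loop Markov equilibria are described by the \emph{Nash system}
\begin{equation}\label{Nash}
\begin{cases}
\displaystyle\partial_tv^i+\mathcal{L}v^i+\sum_{j\neq i}\langle\alpha^j,\nabla_{x_j}v^i\rangle=\Ha(x_i,\nabla_{x_i}v^i,\mm^i_{\mathbf{x}}),\\[2pt]
\alpha^j=-\partial_p\Ha(x_j,\nabla_{x_j}v^j,\mm^j_{\mathbf{x}}),\qquad v^i(T,\mathbf{x})=g(x_i,\mm^i_{\mathbf{x}}).
\end{cases}
\end{equation}
A solution is called \emph{classical} if it is continuous on $[0,T]\times M^n$, of class $\Cc^{1,2}$ for $t<T$, and has bounded spatial gradient. No bound uniform in $n$ is assumed. We do not discuss existence, which follows from standard parabolic theory when $\partial_p\Ha$ is bounded. We denote by $\mathbf{X}=(X^1,\dots,X^n)$ the trajectory generated by the feedbacks $\alpha^j$.

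The proof below compares $v^i$ with the master field, as in \cite{CDLL}. Since $U$ is only Lipschitz, we work on short intervals and argue by backward induction. See \cite{MZ} for related results in the monotone case.

\begin{thm}\label{nash}
Assume \emph{(H1)} and \emph{(H2)}, and let $N_0\leq N\leq\infty$. Set $\rho_n=n^{-2/(d+4)}$. There exists $C$, independent of $n$, such that every classical solution of \eqref{Nash} satisfies
$$
\sup_{i,t,\mathbf{x}}\big|v^i(t,\mathbf{x})-U(t,\mm_{\mathbf{x}})(x_i)\big|^2\leq C\rho_n .
$$
Moreover, if $\mathbf{X}_0=\mathbf{x}$ and $\mu$ is the equilibrium started from $\mu_0$ and driven by the same $W$, then
$$
\sup_{t\leq T}\E\big[W_2^2(\mm_{\mathbf{X}_t},\mu_t)\big]\leq C\big(W_2^2(\mm_{\mathbf{x}},\mu_0)+\rho_n\big).
$$
\end{thm}

\begin{proof}
Let $\mathsf{e}(t)=\sup_{i,\mathbf{x}}|v^i(t,\mathbf{x})-U(t,\mm_{\mathbf{x}})(x_i)|^2$. By (H2), $\mathsf{e}(T)\leq C/n\leq C\rho_n$. By the maximum principle, $|v^i|\leq\sup|g|+T\sup|\Ha(\cdot,0,\cdot)|$.

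Let $t<t'\leq\min(t+\delta,T)$, where $\delta\leq1$ will be chosen later. Start $\mathbf{X}$ from $\mathbf{x}$ at time $t$. Let $\mu$ be the $U$-flow started from $\mm_{\mathbf{x}}$ at time $t$, and let $u$ be its value. We construct both in the filtration of $W$, so that $u$ is continuous. Set
$$
D=\sup_{t\leq s\leq t'}\E\big[W_2^2(\mm_{\mathbf{X}_s},\mu_s)\big].
$$

\smallskip
\noindent\emph{Backward estimate.} Fix $i$. Write $\mm^i_s=\mm^i_{\mathbf{X}_s}$ and
$$
Y_s=v^i(s,\mathbf{X}_s)-u_s(X^i_s),\qquad q_s=\nabla_{x_i}v^i(s,\mathbf{X}_s),\qquad p_s=\nabla u_s(X^i_s).
$$
By \eqref{Nash} and Lemma \ref{L IW}, the drift of $Y$ is
$$
\Ha(X^i_s,q_s,\mm^i_s)-\Ha(X^i_s,p_s,\mu_s)-\langle\partial_p\Ha(X^i_s,q_s,\mm^i_s),q_s-p_s\rangle .
$$
Since $\partial_p^2\Ha$ and $p_s$ are bounded, its absolute value is at most $C_2|q_s-p_s|^2+C\,W_2(\mm^i_s,\mu_s)$. Computing the brackets of $Y$ with $B^i$ shows that $\d\langle Y\rangle_s\geq2\kappa|q_s-p_s|^2\d s$.

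We use the test function familiar from quadratic backward SDEs \cite{Kob},
$$
\psi(y)=\frac{e^{\gamma|y|}-1-\gamma|y|}{\kappa\gamma^2},\qquad\gamma=\frac{C_2}{\kappa},
$$
which satisfies $\kappa\psi''-C_2|\psi'|=1$. The process $Y$ is bounded uniformly in $n$, so $\psi(Y)$, $\psi'(Y)^2$ and $Y^2$ are comparable. By It\^o's formula, the drift of $\psi(Y_s)$ is at least
$$
|q_s-p_s|^2-C\psi(Y_s)-C\,W_2^2(\mm^i_s,\mu_s).
$$
Since $u_{t'}=U(t',\mu_{t'})$ and $U$ is Lipschitz, $\E[Y_{t'}^2]\leq C(\mathsf{e}(t')+D)$. Gr\"onwall's lemma gives
\begin{equation}\label{nashback}
Y_t^2+\E\int_t^{t'}|q_s-p_s|^2\d s\leq C\big(\mathsf{e}(t')+D+\rho_n\big).
\end{equation}

\smallskip
\noindent\emph{Forward estimate.} Let $\bar X^i$ start from $x_i$, with the same noises as $X^i$ and the feedback $b_s=\bb(u_s,\mu_s)$. Given $W$, the $\bar X^i_s$ are independent, and the average of their laws is $\mu_s$. By Lemma \ref{L emp}, $\E[W_2^2(\mm_{\bar{\mathbf{X}}_s},\mu_s)]\leq C\rho_n$. Moreover,
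$$
|\alpha^i_s-b_s(X^i_s)|\leq C|q_s-p_s|+C\,W_2(\mm^i_s,\mu_s).
$$
By Young's inequality, the drift of $|X^i_s-\bar X^i_s|^2$ is at most
$$
(C+\delta^{-1})|X^i_s-\bar X^i_s|^2+\delta|\alpha^i_s-b_s(X^i_s)|^2 .
$$
Since $t'-t\leq\delta$, Gr\"onwall's lemma and \eqref{nashback} give $\E|X^i_s-\bar X^i_s|^2\leq C\delta(\mathsf{e}(t')+D+\rho_n)$. Averaging over $i$, we obtain
$$
D\leq C\rho_n+C\delta\big(\mathsf{e}(t')+D+\rho_n\big),
$$
where $C$ does not depend on $\delta$ or on $n$.

\smallskip
\noindent\emph{Conclusion.} Fix $\delta$ with $C\delta\leq1/2$. Then $D\leq C(\mathsf{e}(t')+\rho_n)$. Since $i$ and $\mathbf{x}$ are arbitrary, \eqref{nashback} gives $\mathsf{e}(t)\leq C(\mathsf{e}(t')+\rho_n)$. After at most $\lceil T/\delta\rceil$ steps we obtain $\sup_t\mathsf{e}(t)\leq C\rho_n$, which is the first assertion. It follows that $D\leq C\rho_n$ on every interval of length at most $\delta$, for every starting point.

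For the second assertion, let $\mu$ now be the equilibrium started from $\mu_0$. Let $t_j=j\delta$, and let $\mu^{(j)}$ be the $U$-flow started from $\mm_{\mathbf{X}_{t_j}}$ at time $t_j$. We condition on the past at time $t_j$. The bound on $D$ and Theorem \ref{main} (3) give, for $t_j\le s\le\min(t_{j+1},T)$,
$$
\E\big[W_2^2(\mm_{\mathbf{X}_s},\mu_s)\big]\leq2\E\big[W_2^2(\mm_{\mathbf{X}_s},\mu^{(j)}_s)\big]+2\E\big[W_2^2(\mu^{(j)}_s,\mu_s)\big]\leq C\rho_n+C\,\E\big[W_2^2(\mm_{\mathbf{X}_{t_j}},\mu_{t_j})\big].
$$
An induction on $j$ completes the proof.
\end{proof}

\section{Examples}\label{S 5}

\subsection{Quadratic costs and gradient noise}

Assumptions (H1) and (H2) hold for
$$
\Ha(x,p,\mu)=\frac12|p|^2+\langle V(x,\mu),p\rangle-f(x,\mu)
$$
whenever $V$, $f$ and $g$ have the form $\int_Mk(x,y)\d\mu(y)$ with smooth kernels. No sign or symmetry is required of the kernels.

Suppose that $V=0$. Then $\bb(u,\mu)=-\nabla u$. Choose each $e_k$ to be either a gradient or divergence-free, and delete the divergence-free fields from the noise. Section \ref{S 3} uses only upper bounds on the $\sigma_k$. In Section \ref{S 4}, all the drifts may be taken to be gradients, so the shifts involve only the remaining fields. Hence all our results hold for a noise $\sigma_k=\nabla\phi_k$, where the $\phi_k$ are multiples of the eigenfunctions of $\Delta$.

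These are the constant vector fields $V_{\phi_k}$ of Otto's calculus. In the notation of \cite{Martin}, the equilibrium then formally solves
$$
\circ\,\bar{\mathrm{d}}\mu_t=\sum_kV_{\phi_k}(\mu_t)\circ\d W^k_t-\big(V_{U(t,\mu_t)}(\mu_t)+\kappa\bar\nabla\mathrm{Ent}(\mu_t)\big)\d t .
$$

\subsection{A synchronization game on the circle}\label{S Kuramoto}

The following finite-horizon variant of the Kuramoto game \cite{CCS} shows that uniqueness is indeed created by the spatial structure of the noise. Let $M=\mathbb{R}/2\pi\mathbb{Z}$, let $\mu_0$ be uniform, and let
$$
\Ha=\frac12|p|^2,\qquad g(x,\mu)=-\beta\int_M\cos(x-y)\d\mu(y).
$$

Take first $N=0$. Consider the control problem with terminal cost $-a\cos x$, and let $p_T$ be the kernel of $e^{T\kappa\Delta}$. By the Hopf--Cole transform, the optimal terminal position of a player started from $x$ has a density proportional to $p_T(x,y)e^{a\cos y/(2\kappa)}$. The resulting terminal law $\mu_T^a$ is even. The function $\gamma(a)=\int\cos y\d\mu_T^a(y)$ is continuous, is smaller than $1$, and tends to $1$ as $a\to\infty$. Every solution of $a=\beta\gamma(a)$ gives an equilibrium. Choose $a_0>0$ with $\gamma(a_0)\geq1/2$. For $\beta>2a_0$ there is a solution in $(a_0,\beta)$, and its rotations form a continuum of equilibria.

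For $N=1$, the field $\sigma_1$ is constant. The change of variable $x\mapsto x-\sigma_1W^1_t$ preserves the costs, so all these equilibria survive, as in \cite{LW}. The next fields $\sigma_k$ are the Fourier modes. By Theorem \ref{main}, for every $\beta$ and every $\varepsilon>0$, finitely many of them are enough to leave exactly one equilibrium.

\appendix

\section{Appendix}\label{App}

\subsection{Proof of Proposition \ref{P linear}}

We use the triple $H^{r+1}\subset H^r\subset H^{r-1}$ with the scalar product $(\cdot,\cdot)_*$, and the following theorem of Gy\"ongy and Krylov \cite{GK}. Suppose that a process with paths in $L^2(H^{r+1})$ coincides almost everywhere with the sum of a locally square integrable $H^r$-valued martingale and of the time integral of a process with paths in $L^2(H^{r-1})$. Then it has a c\`adl\`ag $H^r$-valued version, and It\^o's formula holds for its squared norm.

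For a solution of \eqref{linear}, this gives, up to a local martingale,
\begin{equation}\label{ito}
\d|u_s|_*^2=-2(u_s,\A u_s+\B z_s+F_s)_*\d s+\d\langle\M\rangle_s,
\end{equation}
where $\langle\M\rangle$ is the compensator of $|\M|_*^2$. The martingale $\M-\sum_k\int z^k\d W^k$ is orthogonal to every $W^k$, so that $\d\langle\M\rangle_s\geq|z_s|_*^2\d s$. By \eqref{coerc} and Young's inequality, for $\beta$ large, the process
$$
e^{\beta s}|u_s|_*^2+\int_{t_0}^se^{\beta a}\Big(C\|F_a\|_{r-1}^2-\frac c2\|u_a\|_{r+1}^2-c\|z_a\|_r^2\Big)\d a
$$
is a local submartingale. We remove the localization by using $\E\sup_s\|u_s\|_r^2<\infty$ and monotone convergence. This proves \eqref{energy}, and uniqueness follows by linearity.

For existence, let $\Pi_j$ be the projection onto the first $j$ eigenfunctions of $\Delta$. It is orthogonal for all the scalar products involved. Applying $\Pi_j$ to the terminal condition and to the integrand in \eqref{linear} gives a finite-dimensional backward SDE with Lipschitz coefficients. It has a square integrable solution $(u^j,\M^j)$ in any filtration, by the usual contraction argument \cite[Section 5]{EPQ}. The computation above bounds $u^j$ in $L^2(\Omega\times[t_0,T];H^{r+1})$ and $z^j$ in $L^2(\Omega\times[t_0,T];\ell^2(H^r))$. Then \eqref{ito} and Lemma \ref{L comm} bound $\M^j_T-\M^j_{t_0}$ in $L^2(\Omega;H^r)$.

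All the operations in \eqref{linear}, including $\M\mapsto z$, are linear and bounded on these spaces. Hence a weak limit solves the equation. The theorem of \cite{GK} provides a c\`adl\`ag version. It\^o's formula and the Burkholder--Davis--Gundy inequality give $\E\sup_t\|u_t\|_r^2<\infty$. \qed

\subsection{Proof of Lemma \ref{L IW}}

Since $H^{r-1}\subset\Cc^3$, the map $x\mapsto\delta_x$ is of class $\Cc^2$ with values in the dual of $H^{r-1}$. Thus $\delta_{X_s}$ is a continuous semimartingale in this dual, whose drift acts on a function $f$ by $(\A f+\langle\alpha_s,\nabla f\rangle)(X_s)$.

On $\Omega\times\Omega^1$, the process $\M$ is still a local martingale, and it is orthogonal to $B$ by independence. Apply the product rule to the pairing $u_s(X_s)=\langle u_s,\delta_{X_s}\rangle$. The drift of $u$ contributes $-(\A u_s+\B z_s+F_s)(X_s)$. The drift of $\delta_X$ contributes $(\A u_s+\langle\alpha_s,\nabla u_s\rangle)(X_s)$. The bracket contributes $\sum_k\langle\sigma_k,\nabla z^k_s\rangle(X_s)=\B z_s(X_s)$. The sum of the three terms is the drift in the statement. \qed

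\subsection{Empirical measures}

\begin{lem}\label{L emp}
Let $\xi_1,\dots,\xi_n$ be independent random points of $M$, and let $\mu$ be the average of their laws. Then $\E[W_2^2(\mm_\xi,\mu)]\leq Cn^{-2/(d+4)}$.
\end{lem}

\begin{proof}
Partition $M$ into at most $Ch^{-d}$ Borel sets $Q$ of diameter at most $h$. Matching as much mass as possible inside each set gives
$$
W_2^2(\mm_\xi,\mu)\leq h^2+\mathrm{diam}(M)^2\sum_Q|\mm_\xi(Q)-\mu(Q)| .
$$
The variable $\mm_\xi(Q)$ has mean $\mu(Q)$ and variance at most $\mu(Q)/n$. By the Cauchy--Schwarz inequality, the expectation of the sum is at most $C(h^{-d}/n)^{1/2}$. We conclude by taking $h=n^{-1/(d+4)}$.
\end{proof}

\section*{Notation table}

\begin{center}\small
\begin{tabular}{ll}
\toprule
\textbf{Symbol}&\textbf{Meaning}\\
\midrule
$\P$, $W_2$&Probability measures on $M$ and Wasserstein distance.\\
$d_*$, $r$, $\|\cdot\|_j$&$\lfloor d/2\rfloor+1$, a fixed even integer $r\geq2d+6$, and the norm of $H^j$.\\
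$\kappa$, $\varepsilon$, $N$&Private diffusivity, intensity of the common noise, number of its modes.\\
$\sigma_k$, $P_N$, $Q_N$, $\eta_N$&Driving fields, projections on low and high modes, constant in \eqref{eta}.\\
$\A$, $\B$&Generator of an uncontrolled player and It\^o--Wentzell operator.\\
$\hh(u,\mu)$, $\bb(u,\mu)$&Hamiltonian and optimal feedback evaluated at $\nabla u$.\\
$A$, $A'$&Bounds \eqref{bound} on the value and on the feedback.\\
$\U_\Lambda$, $\Phi$, $U$&Lipschitz fields, best-response map, master field.\\
$\mm_{\mathbf{x}}$, $\mm^i_{\mathbf{x}}$&Empirical measure, with and without player $i$.\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
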